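\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{conj}[lemma]{Conjecture}
\newtheorem{intthm}{Theorem}
\renewcommand{\theintthm}{\Alph{intthm}}
\theoremstyle{definition}
\newtheorem{rema}[lemma]{Remark}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Op}{\mathrm{Op}_{\mathbb R}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Wr}{\mathrm{Wr}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\C}{\mathbb C}
\newcommand{\jap}{\langle\chi\rangle}

\begin{document}

\title[Real opers and a Paley--Wiener theorem]{Real opers and a Paley--Wiener theorem\\ for the stack of $\PGL_2$-bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

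\begin{abstract}
We determine which square-integrable half-densities come from the Schwartz space of the stack of $\PGL_2$-bundles on a compact Riemann surface of genus $g\ge2$. First, we extend the hermitian form of Faltings and Wakabayashi from one oper with real monodromy to a pair of such opers. Its determinant expresses each spectral projector as an explicit integral of Hecke operators. This proves, in our setting, the conjecture that Hecke eigenfunctions are Schwartz. Second, we show that the image of the Schwartz space consists exactly of the rapidly decreasing series of eigenfunctions. For $g\ge4$ we identify this image with the maximal domain of the quantum Hitchin Hamiltonians, and obtain the essential self-adjointness conjectured by Etingof, Frenkel and Kazhdan.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Theme of this paper}

Fix a compact Riemann surface $X$ of genus $g\ge2$ with canonical bundle $K$. Put $Q:=H^0(X,K^2)$ and $n:=\dim Q=3g-3$. Let $\Bun$ be the stack of $\PGL_2$-bundles on $X$, and let $M\subset\Bun$ be the variety of stable bundles without nontrivial automorphisms.

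The analytic Langlands program of Etingof, Frenkel and Kazhdan (cf.\ \cite{EFK1}, \cite{EFK2}) studies the Hilbert space $\cH$ of square-integrable half-densities on $M$. Two commutative families of operators appear in it. One consists of the Hecke operators $H_x$ $(x\in X)$. The other is the algebra $\cA$ generated by the quantum Hitchin Hamiltonians and their complex conjugates.

The theory has two candidates for a space of test functions. The first is geometric. It is the Schwartz space $\cS(\Bun)$ of half-densities on the stack (cf.\ \cite{BK}, \cite{BKP}, \cite{Sak}), whose elements give half-densities on $M$ by a fibre integration that we denote by $\iota$. The second is analytic (cf.\ \cite[Definition 1.7]{EFK1}):
\begin{equation}
S(\cA):=\{f\in\cH \mid Af\in\cH\text{ for all }A\in\cA\},
\end{equation}
where $Af$ is taken as a distribution on $M$.

For a curve over a finite field, cusp forms have finite support. The corresponding conjecture over a local field says that \emph{every Hecke eigenfunction in $\cH$ comes from $\cS(\Bun)$}; see the introduction of \cite{KP1}, and \cite{BK} for the surrounding program. This is a statement about singularities. The differential equations of an eigenfunction degenerate along the divisor of bundles admitting a nonzero nilpotent Higgs field. The conjecture asserts that the eigenfunction is nevertheless a fibre integral of something smooth. We are thus led to the following question: \emph{which elements of $\cH$ come from $\cS(\Bun)$, and how are they related to $S(\cA)$?}

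\subsection{Statement of results}

The earlier results known to us go from the stack to $M$. In rank two, Braverman, Kazhdan and Polishchuk \cite{BKP} showed that $\iota$ produces smooth half-densities on the very stable locus. Kazhdan and Polishchuk \cite{KP1}, \cite{KP2} studied their boundedness and square-integrability over non-archimedean fields. We know of no result in the opposite direction for a curve of genus at least two over $\C$.

On the spectral side, compactness of the Hecke operators for $\PGL_2$ was proved in genus zero in \cite{EFK3}, in genus one in \cite{Kly}, and in every genus in the recent preprint \cite{Com}. We use the last result as an input. From it we obtain an orthogonal decomposition
\begin{equation}\label{eq:dec}
\cH=\widehat{\bigoplus}_{\chi\in\Op}\cH_\chi,\qquad\dim\cH_\chi<\infty
\end{equation}
(cf.\ Proposition \ref{prop:spec}). Here $\Op\subset Q$ is the set of opers with real monodromy, with the uniformizing oper as origin.

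For $\chi\in\Op$ with developing map $\delta$, put $\Phi_\chi:=2\,\mathrm{Im}(\delta)/|\delta'|$. The transversality theorems of Faltings \cite{Fal} and Wakabayashi \cite{Wak} rest on the positivity of a cup product on the tangent space to the opers. In rank two it is a constant multiple of
\[
(q,q')\longmapsto\int_X\Phi_\chi^2\,q\,\overline{q'}
\]
(cf.\ \cite[Theorem 6.1]{Wak}). We use this positivity to invert an operator. Let $G_\chi$ be the Gram matrix of the form in a basis $q_1,\dots,q_n$ of $Q$, and define
\begin{equation}\label{eq:Pi}
\kappa_\chi:=\frac{|\det(q_a(x_i))|^2}{n!\,\det G_\chi}\prod_{i=1}^n\Phi_\chi(x_i),
\qquad
\Pi_\chi:=\int_{X^n}\kappa_\chi\,H_{x_1}\cdots H_{x_n}.
\end{equation}
The Hecke operators are normalized as in \S\ref{ss:eig}.

\begin{intthm}[= Theorems \ref{thm:proj} and \ref{thm:A}]\label{A}
The operator $\Pi_\chi^2$ is the orthogonal projection onto $\cH_\chi$. Every joint eigenfunction of the Hecke operators in $\cH$ belongs to $\iota(\cS(\Bun))$.
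\end{intthm}

The construction can be made uniform in $\chi$. Write $P_\chi:=\Pi_\chi^2$, fix a norm on $Q$, and put $\jap:=2+\|\chi\|$. Consider the Fr\'echet space
\[
\cH^\infty:=\Bigl\{f\in\cH\Bigm|\sum_{\chi}\jap^{2k}\|P_\chi f\|^2<\infty\text{ for all }k\Bigr\}.
\]
Our main result is the following theorem of Paley--Wiener type.

\begin{intthm}[= Theorem \ref{thm:B}]\label{B}
We have $\iota(\cS(\Bun))=\cH^\infty$. Moreover, $\iota$ has a continuous linear right inverse on $\cH^\infty$. Its values are smooth sections supported in one compact subset of one chart of $\Bun$.
\end{intthm}

It is conjectured in \cite{EFK1} that the elements of $\cA$, taken on the domain $S(\cA)$, have commuting normal closures. That paper proves this for $\mathbb P^1$ with four marked points. In \cite[\S1.3]{EFK2} it is further expected that $S(\cA)$ is described by a growth condition on eigenfunction expansions.

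\begin{intthm}[= Theorem \ref{thm:C}]\label{C}
Suppose that $g\ge4$. Then
\[
S(\cA)=\cH^\infty=\iota(\cS(\Bun)).
\]
On this domain the elements of $\cA$ have strongly commuting normal closures, and the symmetric ones are essentially self-adjoint.
\end{intthm}

\begin{rema}
(i) Determinantal orthogonality relations like Proposition \ref{prop:orth} are classical in multiparameter spectral theory (cf.\ \cite{Atk}). The weight in \eqref{eq:Pi} is a form of Sklyanin's measure; see \cite{GT}, and \cite{AT} for its use in genus zero. Averaging Hecke operators over many points was proposed by Kontsevich (cf.\ \cite[\S1.2]{EFK2}). Hecke operators are applied to square-integrability on the stack in \cite{KP2}, and Proposition \ref{prop:L2} is in the same spirit. What we add is the projector \eqref{eq:Pi} and the uniform lifting of eigenfunctions that it permits.

(ii) We treat curves over $\C$ without marked points. We do not prove Theorem \ref{C} for $g=2,3$. We do not decide which $\cH_\chi$ are nonzero, and the proofs do not need this. For $\PGL_m$ with $m\ge3$ we obtain only a conditional result (cf.\ Proposition \ref{prop:m}).
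\end{rema}

\subsection{Organization of this paper}

In \S\ref{s:2} we define the Schwartz space and the Hecke operators and state the results that we quote. In \S\ref{s:3} we study the pairing attached to two real opers and bound it polynomially. In \S\ref{s:4} we normalize the Hecke eigenvalues and construct the projectors. Theorems \ref{A}, \ref{B} and \ref{C} are completed in \S\ref{s:5}.

\section{Half-densities on the stack of bundles}\label{s:2}

This section fixes the framework. It ends with the integrability properties that let us pass between $M$ and $\Bun$.

\subsection{Charts and the Schwartz space}

For a holomorphic line bundle $L$, let $|L|$ be the smooth line bundle whose transition functions are the absolute values of those of $L$. On a complex manifold $Y$, densities are sections of $|K_Y|^2$ and half-densities are sections of $|K_Y|$. We write $(f,f'):=\int_Mff'$ for the bilinear pairing on $\cH$.

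We represent $\PGL_2$-bundles by rank two vector bundles up to twist. The stack $\Bun$ is smooth of dimension $n$ and has two components. Its regular functions are locally constant. The complement of $M$ has codimension at least $g-1$.

A \textbf{chart} is a smooth morphism $\pi:Y\to\Bun$ from a quasi-projective variety of pure dimension. Let $\cS(Y)$ be the space of Schwartz sections (cf.\ \cite{AG}) of $|K_Y|^2\otimes\pi^*|K_{\Bun}|^{-1}$, and let $\cS_c(Y)$ be the dense subspace of compactly supported ones. The space $\cS(\Bun)$ is the quotient of $\bigoplus_Y\cS(Y)$ that identifies a section with its push-forwards along smooth morphisms of charts. Integration along the fibres of $\pi$ over $M$ defines $\iota$, wherever it converges. Thus
\begin{equation}\label{eq:iota}
(\iota\phi,f)=\int_Y\phi\cdot\pi^*f .
\end{equation}
Here $\pi^*f$ is defined almost everywhere on $Y$.

Call a chart \textbf{standard} if $Y$ is affine and is equipped with \'etale coordinates and an algebraic trivialization of $\pi^*K_{\Bun}$. On such a chart we regard $\phi$ and $\pi^*f$ as functions, and integrate against the coordinate measure. By a partition of unity, every element of $\cS(Y)$ (resp., $\cS_c(Y)$) is the push-forward of a section of the same kind on a standard chart.

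A \textbf{distribution on $\Bun$} is a family of generalized sections of $\pi^*|K_{\Bun}|$, one for each chart, compatible with smooth pull-back. Holomorphic differential operators on $K_{\Bun}^{1/2}$ act on distributions. On a standard chart this action is given by an algebraic differential operator on $Y$, which we call a lift.

\subsection{Hecke operators}

Let $Z$ be the stack of pairs $(x,E'\subset E)$ with $E/E'$ of length one and supported at $x\in X$. Let $p$ and $p'$ send such a pair to $E$ and $E'$. Both $(x,p)$ and $(x,p')$ are $\mathbb P^1$-bundles over $X\times\Bun$. Since $E(-x)\subset E'$, they are exchanged by an involution of $Z$.

If $\ell\subset E_x$ is the image of $E'_x$, the two relative tangent lines are $\mathrm{Hom}(\ell,E_x/\ell)$ and $\mathrm{Hom}((E_x/\ell)\otimes K_x,\ell)$. Their product is $K_x^{-1}$, so
\begin{equation}\label{eq:a}
K_{Z/X}^2\cong p^*K_{\Bun}\otimes p'^*K_{\Bun}\otimes K .
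\end{equation}
Through this isomorphism, the formula
\[
(H_xf)(E):=\int_{\ell\in\mathbb P(E_x)}f(E'_\ell)
\]
defines a half-density with values in $|K_x|^{-1}$. Up to a positive constant, this is the Hecke operator of \cite{EFK2}. Its kernel is positive and symmetric, and it exchanges the two components of $\Bun$. For $x\neq y$, the two orders of modification at $x$ and $y$ give the same density, because \eqref{eq:a} is constructed locally at the point of modification. The same correspondence takes a distribution $u$ on $\Bun$ to a distribution $\mathbb Hu:=(x,p)_*p'^*u$ on $X\times\Bun$.

For a chart $Y$, let $Y_k$ be the variety parametrizing a point $y\in Y$ together with a chain of modifications $\pi(y)=E_0\supset\dots\supset E_k$ at points $x_1,\dots,x_k$. It is projective over $Y$, and the map $(x_1,\dots,x_k,E_k):Y_k\to X^k\times\Bun$ is smooth. So $Y_k$ and its fibres over $X^k$ are charts by means of $E_k$.

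Let $\phi\in\cS_c(Y)$, and let $\kappa$ be a smooth section of $(|K|^3)^{\boxtimes k}$. By \eqref{eq:a}, the product $\kappa\phi$ is an element of $\cS_c(Y_k)$, and
\begin{equation}\label{eq:chain}
\iota(\kappa\phi)=\int_{X^k}\kappa\cdot H_{x_k}\cdots H_{x_1}\,\iota\phi .
\end{equation}
Indeed, the chains with a member outside $M$ form a null set. So \eqref{eq:chain} holds by Tonelli's theorem for nonnegative data, and by Fubini's theorem whenever the left side converges absolutely. The same applies to a single fibre over $X^k$.

\subsection{Quoted results}

\begin{thm}[{\cite[Theorem A]{Com}}]\label{thm:com}
For each $x\in X$, the operator $H_x$ extends to a compact operator on $\cH$.
\end{thm}

The kernel is positive. By monotone convergence and outer regularity, the extension is therefore given on all of $\cH$ by the defining integral, which converges absolutely almost everywhere. In particular, the $H_x$ are self-adjoint, commute, and preserve real half-densities.

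An \textbf{oper} is a holomorphic operator $K^{-1/2}\to K^{3/2}$ of the local form $\partial^2+t$. It also acts on sections of $|K|^{-1}$. Let $L_0$ be the oper of the Fuchsian uniformization. Every oper is $L_\chi:=L_0+\chi$ for a unique $\chi=\sum_a\chi_aq_a\in Q$.

\begin{thm}[{\cite{BD}, \cite{EFK2}}]\label{thm:BD}
On each component of $\Bun$, the global holomorphic differential operators on $K_{\Bun}^{1/2}$ form a polynomial algebra on second order operators $D_1,\dots,D_n$. Up to a constant, their symbols are the coordinates of the Hitchin map. They can be chosen so that every distribution $u$ on $\Bun$ satisfies
\begin{equation}\label{eq:oper}
\Bigl(L_0+\sum_aq_aD_a\Bigr)\mathbb Hu=0,\qquad D_a\mathbb Hu=\mathbb HD_au .
\end{equation}
\end{thm}

In \cite{EFK2} these equations are stated for test half-densities. They are deduced from identities in the $\mathcal D$-module direct image along $Z\to X\times\Bun$, which the Hecke eigensheaf theorem of \cite{BD} computes on the whole stack. Integration along the fibres of $Z$ factors through this direct image, so the equations apply to distributions. We have $\cA=\C[D_1,\dots,D_n,\overline D_1,\dots,\overline D_n]$.

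\begin{thm}[{cf.\ \cite{CLR}}]\label{thm:CLR}
Let $I(t)$, for $t\ge1$, be the integral of a nonnegative semialgebraic density over a semialgebraic family of sets. Suppose that $I(t)$ is always finite. Then $I(t)=O(t^N)$ for some $N$. If $I(t)\to0$ as $t\to\infty$, then $I(t)=O(t^{-\alpha})$ for some $\alpha>0$.
\end{thm}

To be precise, \cite{CLR} shows that $I$ is a polynomial in globally subanalytic functions and their logarithms. For large $t$ it is thus a polynomial in $\log t$ whose coefficients are convergent Puiseux series, and both estimates follow.

\subsection{Integrability}

\begin{prop}\label{prop:L2}
Let $\pi:Y\to\Bun$ be a standard chart, and let $B\subset Y$ be compact.
\begin{itemize}
\item[(i)] There is a constant $C$ with $\int_B|\pi^*f|\le C\|f\|$ for all $f\in\cH$. Equivalently, $\iota(1_B)\in\cH$.
\item[(ii)] The map $\iota:\cS(Y)\to\cH$ is well defined and continuous.
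\item[(iii)] Suppose that $B$ is semialgebraic. Let $h$ be a regular function on $Y$ that is nonzero on each component. Then, for some $\alpha>0$,
\[
\int_{B\cap\{|h|<\varepsilon\}}\pi^*\iota(1_B)=O(\varepsilon^\alpha)\qquad(\varepsilon\to0).
\]
\end{itemize}
\end{prop}

\begin{proof}
(i) It suffices to prove the bound near a given point $y\in Y$. Its validity depends only on $E=\pi(y)$. Indeed, two points of two charts over $E$ lift to one point of the fibre product, and both projections are submersions.

Choose $E_0\in M$. A sufficiently negative twist of $E$ embeds in $E_0$. Hence there is a chain of modifications from $E_0$ to $E$, at points $x_1,\dots,x_k$. Take $\psi\in C_c^\infty(M)$ nonnegative and positive at $E_0$. On the fibre of $M_k$ over $(x_1,\dots,x_k)$ we have
\[
\int\psi(E_0)\,|f(E_k)|=(H_{x_k}\cdots H_{x_1}\psi,|f|)\le C\|f\|
\]
by Theorem \ref{thm:com}. This is the required bound near the chosen chain.

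(ii) The variety $Y\times_MY$ carries a positive semialgebraic density $\mu$ with $(\iota\phi,\iota\phi')=\int(\phi\boxtimes\phi')\,\mu$. Embed $Y$ as a closed subvariety of an affine space, and put $B_t:=\{\|y\|\le t\}$. By (i), $\|\iota(1_{B_t})\|^2=\mu(B_t\times_MB_t)$ is finite. By Theorem \ref{thm:CLR} it grows polynomially. Summing over dyadic shells gives $\|\iota(|\phi|)\|\le C\sup_y(1+\|y\|)^N|\phi(y)|$ for some $N$.

(iii) The integral equals $\mu\bigl((B\cap\{|h|<\varepsilon\})\times_MB\bigr)$. It tends to zero by dominated convergence, so Theorem \ref{thm:CLR} applies with $t=1/\varepsilon$.
\end{proof}

By (i), each $f\in\cH$ is a locally integrable distribution on $\Bun$. By Fubini's theorem, $\mathbb Hf$ is represented by $x\mapsto H_xf$.

We will also use the following observation. Suppose that $Y\to S\times\Bun$ is smooth, where $S$ is a smooth variety, and that $\phi\in\cS_c(Y)$. Then the push-forward of $\phi\cdot\pi^*f$ to $S$ is a smooth density. To see this, pass to a chart $Y'$ of $\Bun$, push $\phi$ forward to a test section on $S\times Y'$, and pair with $f$ in the second variable. In particular, $x\mapsto(H_x\psi,f)$ is smooth for $\psi\in C_c^\infty(M)$.

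\section{Opers with real monodromy}\label{s:3}

This section takes place on the curve. We extend the form of Faltings and Wakabayashi to two opers, and we control its dependence on the oper.

\subsection{The single-valued solution}

For a real smooth section $\beta$ of $|K|^{-1}$, the expression
\[
\Wr(\beta):=|\partial\beta|^2-\beta\,\partial\bar\partial\beta
\]
does not depend on the coordinate. Where $\beta\neq0$, it equals $-\beta^2\partial\bar\partial\log|\beta|$.

Let $\Op$ be the set of $\chi$ such that the projective monodromy of $L_\chi$ is conjugate into $\mathrm{PSL}_2(\mathbb R)$. For $\chi\in\Op$, choose a developing map $\delta$ equivariant for this real monodromy. Then $\Phi_\chi=2\,\mathrm{Im}(\delta)/|\delta'|$ is a real smooth section of $|K|^{-1}$, and
\begin{equation}\label{eq:Phi}
L_\chi\Phi_\chi=0,\qquad\Wr(\Phi_\chi)=1 .
\end{equation}
For the uniformizing oper we take $\Phi_0>0$.

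\begin{lemma}\label{lem:real}
Let $\chi\in Q$, and let $\beta$ be a real smooth section with $L_\chi\beta=0$ and $\Wr(\beta)=1$. Then $\chi\in\Op$ and $\beta=\pm\Phi_\chi$.
\end{lemma}

\begin{proof}
In a projective coordinate $z$ for $L_\chi$ we have $\partial^2\beta=0$. So $\beta=a|z|^2+bz+\bar b\bar z+c$ with $a,c$ real and $|b|^2-ac=1$. This is an indefinite hermitian form preserved by the monodromy, whence $\chi\in\Op$. The monodromy of an oper is irreducible. So the invariant form is unique up to a real factor, and $\Wr$ fixes that factor up to sign.
\end{proof}

\subsection{The pairing attached to two opers}

For $\chi,\chi'\in\Op$, put
\[
G_{\chi,\chi'}:=\Bigl(\int_X\Phi_\chi\Phi_{\chi'}\,q_a\overline{q_b}\Bigr)_{1\le a,b\le n},\qquad G_\chi:=G_{\chi,\chi}.
\]

\begin{prop}\label{prop:orth}
The matrix $G_\chi$ is positive definite, and $G_{\chi,\chi'}$ is singular if $\chi\ne\chi'$. Consequently,
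\begin{equation}\label{eq:orth}
\int_{X^n}\kappa_\chi\prod_{i=1}^n\Phi_{\chi'}(x_i)=
\begin{cases}1&\text{if }\chi=\chi',\\0&\text{otherwise.}\end{cases}
\end{equation}
\end{prop}

\begin{proof}
We have $\int\Phi_\chi^2|q|^2>0$ for $q\ne0$, which is the first assertion. By \eqref{eq:Phi}, for every $q\in Q$,
\[
(\chi'-\chi)\,\Phi_\chi\Phi_{\chi'}\,\bar q=\partial\bigl((\Phi_{\chi'}\partial\Phi_\chi-\Phi_\chi\partial\Phi_{\chi'})\,\bar q\bigr).
\]
The expression being differentiated is a global $(0,1)$-form. By Stokes' theorem, the coordinates of $\chi'-\chi$ give a linear relation among the rows of $G_{\chi,\chi'}$. Finally, expanding both determinants gives
\[
\int_{X^n}|\det(q_a(x_i))|^2\prod_i\Phi_\chi(x_i)\Phi_{\chi'}(x_i)=n!\,\det G_{\chi,\chi'} ,
\]
and \eqref{eq:orth} follows.
\end{proof}

\subsection{Polynomial estimates}

We write $A\prec A'$ if $A\le C\jap^NA'$, with constants $C,N$ that depend neither on $\chi$ nor on the functions being estimated. They may depend on an order of differentiation.

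\begin{prop}\label{prop:poly}
For $\chi\in\Op$ the following hold.
\begin{itemize}
\item[(i)] $|\Phi_\chi|\le\Phi_0$.
\item[(ii)] $\|\Phi_\chi\|_{C^k}\prec1$ for each $k$, and $(\det G_\chi)^{-1}\prec1$. Hence $\|\kappa_\chi\|_{C^k}\prec1$, and $|\kappa_\chi|\prec\kappa_0$ pointwise.
\item[(iii)] The number of $\chi\in\Op$ with $\jap\le T$ is bounded by a power of $T$.
\end{itemize}
\end{prop}

\begin{proof}
(i) This is the Ahlfors--Schwarz argument. At a maximum of $|\Phi_\chi|/\Phi_0$ we have $0\ge\partial\bar\partial\log(|\Phi_\chi|/\Phi_0)=\Phi_0^{-2}-\Phi_\chi^{-2}$.

(ii) Work in a finite atlas, and put $r:=c\jap^{-1/2}$ with $c>0$ small and fixed. Rescale a disc $B(x,r)$ to the unit disc. The elliptic equation $L_\chi\Phi_\chi=0$ then has uniformly bounded holomorphic coefficients. Interior estimates give
\begin{equation}\label{eq:int}
|\nabla^k\Phi_\chi(x)|\le C_k\,r^{-k-1}\|\Phi_\chi\|_{L^2(B(x,r))}.
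\end{equation}
Together with (i), this bounds the $C^k$-norms.

Inserting \eqref{eq:int} into $\Wr(\Phi_\chi)=1$ gives $\|\Phi_\chi\|^2_{L^2(B(x,r))}\ge c'r^4$ for every $x$. If $\|q\|=1$, then $|q|$ is bounded below by a fixed positive constant on some such disc. Thus $\int\Phi_\chi^2|q|^2\ge c''r^4$, which bounds $(\det G_\chi)^{-1}$.

(iii) Consider the functions $\prod_i\Phi_\chi(x_i)/\Phi_0(x_i)$ on $X^n$. By Proposition \ref{prop:orth}, they are orthogonal for the finite measure $|\det(q_a(x_i))|^2\prod_i\Phi_0(x_i)^2$. Normalize them in $L^2$. By (ii), those with $\jap\le T$ have Lipschitz constants $O(T^N)$.

Partition $X^n$ into $O(T^{2nN})$ pieces so small that each of these functions is within $L^2$-distance $1/2$ of the space $W$ of step functions. Each then has a projection to $W$ of squared norm at least $3/4$. By Bessel's inequality, their number is at most $\frac43\dim W$.
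\end{proof}

\section{Spectral projectors}\label{s:4}

Equation \eqref{eq:oper} determines a Hecke eigenvalue only up to a scalar, and our estimates require that scalar. We first find it by a quadratic identity among Hecke operators. The projectors then follow from Proposition \ref{prop:orth}.

\subsection{A Wronskian identity}

\begin{prop}\label{prop:wr}
There is a positive locally constant function $\gamma$ on $M$ with the following property. Let $f\in\cH$ and $\psi\in C_c^\infty(M)$, and write $F(x,y):=(H_yH_x\psi,f)$ in a local coordinate on $X$. Then $F$ extends smoothly from $\{x\neq y\}$ across the diagonal, and
\begin{equation}\label{eq:wr}
(\partial_x-\partial_y)(\bar\partial_x-\bar\partial_y)F\big|_{x=y}=-2\,(\gamma\psi,f).
\end{equation}
\end{prop}

\begin{proof}
We may assume that $\psi$ has small support and that $x,y$ lie in a small disc with coordinate $z$.

\emph{Step 1: the double modifications.} Let $\cQ$ be the smooth variety of pairs $E''\subset E$ with $E\in M$ and $E/E''$ of length two. It is projective over $M$. Let $\tau:\cQ\to X^{(2)}$ be the support map to the symmetric square. Put $\Sigma:=\{E''=E(-x)\}\cong X\times M$, which has codimension three in $\cQ$.

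Outside $\Sigma$ the quotient $E/E''$ is cyclic. There the map $(\tau,E''):\cQ\to X^{(2)}\times\Bun$ is smooth, and $M_2\to\cQ\times_{X^{(2)}}X^2$ is an isomorphism.

Near $\Sigma$ we have coordinates $(E'',A)\in M\times\mathfrak{gl}_2(\C)$, defined by $E=(z-A)^{-1}E''$ in a local frame of $E''$. In these coordinates $\tau$ is the characteristic polynomial of $A$, and $\Sigma$ is the locus where $A$ is scalar.

\emph{Step 2: the density.} Put $\omega:=K_{\cQ}\otimes\tau^*K_{X^{(2)}}^{-1}$. Let $\mathcal N$ be the descent of $K\boxtimes K$ to $X^{(2)}$. Applying \eqref{eq:a} twice gives, on the double cover $M_2$ of $\cQ\setminus\Sigma$, an isomorphism
\begin{equation}\label{eq:a2}
\omega^2\cong K_{\Bun}|_E\otimes K_{\Bun}|_{E''}\otimes\tau^*\mathcal N .
\end{equation}
Its absolute value is invariant under exchanging the two modifications. So the exchange multiplies it by a locally constant factor. This factor is $1$, because the isomorphism does not vanish on the ramification divisor. Hence \eqref{eq:a2} descends to $\cQ\setminus\Sigma$, and it extends across $\Sigma$ by Hartogs' theorem.

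It follows that $F$ is the integral of $\psi(E)f(E'')$ over the fibres of $\tau$. Near $\Sigma$ the fibre density is
\[
|a|\cdot|dE''\wedge dA/d\tau|^2,
\]
where $a$ is a holomorphic unit.

The restriction $a|_\Sigma$ does not depend on the choices. Indeed, along $\Sigma$ the $A$-directions form the space $\mathrm{End}(E_x)\otimes K_x^{-1}$, so $dA$ does not depend on the frame. Under a change of $z$, the forms $dA$ and $d\tau$ and the frame of $\mathcal N$ are multiplied by the fourth, third and second powers of its derivative, and these factors cancel in \eqref{eq:a2}. The construction makes sense over all of $\Bun$. So $a|_\Sigma$ comes from a regular function on $X\times\Bun$, and it is locally constant.

\emph{Step 3: the limit formula.} Split the integral by a smooth cutoff equal to $1$ near $\Sigma$. By the observation at the end of \S\ref{s:2}, the part away from $\Sigma$ is smooth on $X^{(2)}$. It is thus a smooth function of $x+y$ and $(x-y)^2$, and it contributes nothing to \eqref{eq:wr}.

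In the other part, integrate first over $E''$. This gives a smooth compactly supported function $m(A)$ with $m(x\cdot\mathrm{Id})=\int_M|a|_\Sigma\,\psi f$. By the Schur decomposition of a matrix, this part of $F$ is a positive constant times
\[
\int_{\C}\int_{U(2)}m\Bigl(k\begin{pmatrix}s+\epsilon&u\\0&s-\epsilon\end{pmatrix}k^{-1}\Bigr)dk\,d^2u,
\qquad x=s+\epsilon,\quad y=s-\epsilon .
\]
What remains is the limit formula of Gelfand--Naimark and Harish-Chandra, which we recall. By \cite{Sch}, the inner integral is a smooth function $\tilde m(s,\epsilon^2,2|\epsilon|^2+|u|^2)$ of the basic $U(2)$-invariants. Applying $\partial_\epsilon\bar\partial_\epsilon$ at $\epsilon=0$ gives
\[
2\int_\C(\partial_3\tilde m)(s,0,|u|^2)\,d^2u=-2\pi\,m(s\cdot\mathrm{Id}).
\]
Since $\partial_\epsilon=\partial_x-\partial_y$, this proves \eqref{eq:wr}.
\end{proof}

\subsection{Hecke eigenvalues}\label{ss:eig}

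By Theorem \ref{thm:com}, the space $\cH$ has an orthonormal basis $\{f_j\}$ of real joint eigenvectors. Write $H_xf_j=\beta_j(x)f_j$. Each $\beta_j$ is a real section of $|K|^{-1}$, and it is smooth by the end of \S\ref{s:2}.

For $f=f_j$ we have $F(x,y)=\beta_j(x)\beta_j(y)(\psi,f_j)$. So \eqref{eq:wr} reads
\[
\Wr(\beta_j)f_j=\gamma f_j .
\]
In particular $\beta_j\neq0$. Since $H_x$ exchanges the components of $M$, the function $f_j$ is nonzero on both, and so $\gamma$ is constant. \emph{From now on we divide the Hecke operators by $\sqrt\gamma$.} Thus $\Wr(\beta_j)=1$ for all $j$.

For $\chi\in\Op$, let $\cH_\chi$ be the span of the $f_j$ with $\beta_j=\pm\Phi_\chi$.

\begin{prop}\label{prop:spec}
The decomposition \eqref{eq:dec} holds. Every $f\in\cH_\chi$ satisfies
\begin{equation}\label{eq:eig}
D_af=\chi_af,\qquad\overline D_af=\overline{\chi_a}f
\end{equation}
as a distribution on $\Bun$. Moreover, $H_x$ is strongly continuous in $x$, and $\|H_x\|\le\Phi_0(x)$.
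\end{prop}

\begin{proof}
By \eqref{eq:oper}, we have $L_0\beta_j\otimes f_j+\sum_aq_a\beta_j\otimes D_af_j=0$ on $X\times\Bun$. Pair this with a test half-density on which $f_j$ takes the value $1$. We get $L_\chi\beta_j=0$ for some $\chi\in Q$. By Lemma \ref{lem:real}, $\chi\in\Op$ and $\beta_j=\pm\Phi_\chi$.

Subtracting the two equations gives $\sum_aq_a\beta_j\otimes(D_a-\chi_a)f_j=0$. The $q_a\beta_j$ are linearly independent and $f_j$ is real, so \eqref{eq:eig} follows. Compactness of $H_x$, at a point where $\Phi_\chi(x)\ne0$, gives $\dim\cH_\chi<\infty$. The last assertion follows from Proposition \ref{prop:poly}(i).
\end{proof}

\subsection{The projector attached to an oper}

Proposition \ref{prop:spec} shows that \eqref{eq:Pi} defines a bounded operator.

\begin{thm}\label{thm:proj}
The operator $\Pi_\chi$ vanishes on $\cH_\chi^\perp$ and is a unitary involution of $\cH_\chi$. So $P_\chi=\Pi_\chi^2$ is the orthogonal projection onto $\cH_\chi$.
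\end{thm}

\begin{proof}
Suppose that $\beta_j=\sigma\Phi_{\chi'}$ with $\sigma=\pm1$. By \eqref{eq:orth}, the vector $\Pi_\chi f_j$ equals $\sigma^nf_j$ if $\chi'=\chi$, and it vanishes otherwise.
\end{proof}

\section{Proofs of the main theorems}\label{s:5}

We first lift one eigenfunction to a chart. We then compare every projector with that of the uniformizing oper, in order to lift all eigenfunctions with polynomial bounds.

\subsection{Eigenfunctions are Schwartz}

\begin{thm}[cf.\ Theorem \ref{A}]\label{thm:A}
For every $\chi\in\Op$, we have $\cH_\chi\subset\iota(\cS_c(M_n))$.
\end{thm}

\begin{proof}
By Theorem \ref{thm:proj}, the subspace $\Pi_\chi(C_c^\infty(M))$ is dense in $\cH_\chi$. As $\cH_\chi$ has finite dimension, the two are equal. By \eqref{eq:chain}, $\Pi_\chi\psi=\iota(\kappa_\chi\psi)$, and $\kappa_\chi\psi\in\cS_c(M_n)$.
\end{proof}

Every joint eigenfunction lies in some $\cH_\chi$, so this proves Theorem \ref{A}.

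\subsection{Uniform lifting}

Let $e_1,\dots,e_l$ be the basis vectors $f_j$ that lie in $\cH_0$. By Theorem \ref{thm:A}, there is a standard chart $\pi:Y\to\Bun$ with $e_i\in\iota(\cS_c(Y))$ for all $i$. Choose a compact semialgebraic set $B\subset Y$ containing the supports of their lifts, and put $b:=\iota(1_B)\in\cH$. Then $|e_i|\le Cb$. These data stay fixed from now on.

\begin{lemma}\label{lem:dom}
For $f\in\cH_\chi$, we have
\[
|f|\prec\|f\|\,b\quad\text{almost everywhere},\qquad\|f\|\prec\int_B|\pi^*f| .
\]
\end{lemma}

\begin{proof}
The Hecke kernels are positive and $|\kappa_\chi|\prec\kappa_0$. So every $v\in\cH$ satisfies, almost everywhere,
\[
|\Pi_\chi v|\prec\Pi_0|v|=\sum_i\pm(|v|,e_i)\,e_i\le C\,(|v|,b)\,b .
\]
Taking $v=\Pi_\chi f$ gives the first estimate. For the second, take $v=f$ and pass to $L^2$-norms, using $\|\Pi_\chi f\|=\|f\|$ and $(|f|,b)=\int_B|\pi^*f|$.
\end{proof}

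Recall that a bundle is very stable if it has no nonzero nilpotent Higgs field. Such bundles form a dense open substack (cf.\ \cite{Lau}). Choose a regular function $h$ on $Y$, nonzero on each component, such that $\pi(y)$ is very stable and lies in $M$ whenever $h(y)\ne0$.

Take $\rho\in C_c^\infty(Y)$ with $\rho\ge0$ and $\rho=1$ on $B$. Take a smooth function $\eta\ge0$ that vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. For a constant $N_0>0$, put
\[
\varepsilon_\chi:=\jap^{-N_0},\qquad\rho_\chi:=\rho\cdot\eta(|h|/\varepsilon_\chi).
\]

\begin{lemma}\label{lem:cut}
If $N_0$ is large enough, then for all $\chi\in\Op$ and $f\in\cH_\chi$ the function $\rho_\chi\,\pi^*f$ is smooth, and
\[
\|f\|^2\prec\int_Y\rho_\chi|\pi^*f|^2,\qquad\|\rho_\chi\,\pi^*f\|_{C^k}\prec\|f\|\quad\text{for each }k.
\]
\end{lemma}

\begin{proof}
Write $u:=\pi^*f$. By Lemma \ref{lem:dom} and Proposition \ref{prop:L2}(iii), there are $C,N,\alpha>0$, independent of $N_0$, with
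\[
\int_{B\cap\{|h|<2\varepsilon_\chi\}}|u|\le C\jap^N\varepsilon_\chi^\alpha\int_B|u| .
\]
Since $\jap\ge2$, a large $N_0$ makes the factor on the right at most $1/2$ for every $\chi$. Then $\|f\|\prec\int_{B\cap\{|h|\ge2\varepsilon_\chi\}}|u|$. On this set $\rho_\chi=1$, so the Cauchy--Schwarz inequality gives the first estimate.

For the second estimate, note that $u$ is annihilated by finitely many algebraic differential operators. These are the lifts of the $D_a-\chi_a$, and the first order operators expressing that $u$ is pulled back from $\Bun$. A covector at which all their symbols vanish is a nilpotent Higgs field. Over $\{h\ne0\}$ it is therefore zero.

Let $\xi_i$ be the symbol of the coordinate derivative $\partial_i$. By the Nullstellensatz, there is $m\ge1$ such that every $(h\xi_i)^m$ lies in the homogeneous ideal generated by these symbols. Hence
\begin{equation}\label{eq:ell}
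h^m\partial_i^mu=\sum_{|\nu|<m}c_{i,\nu}\,\partial^\nu u\qquad\text{for all }i,
\end{equation}
where the $c_{i,\nu}$ are regular on $Y$ and affine-linear in $\chi$.

Let $y\in\mathrm{supp}(\rho_\chi)$, and put $r:=c\,\varepsilon_\chi^m/\jap$ with $c>0$ small and fixed. On the polydisc of radius $r$ about $y$ we have $|h|\ge\varepsilon_\chi/2$. Divide \eqref{eq:ell} by $h^m$ and rescale to the unit polydisc. We obtain an overdetermined elliptic system with the fixed principal part $(\partial_i^m)_i$ and uniformly bounded holomorphic coefficients.

Interior estimates show that $u$ is smooth near $y$. They bound $|\nabla^ku(y)|$ by $C_kr^{-k-2\dim Y}$ times the $L^1$-norm of $u$ on the polydisc. By Proposition \ref{prop:L2}(i), that norm is at most $C\|f\|$. Since $r^{-1}\prec1$ and $\|\rho_\chi\|_{C^k}\prec1$, the second estimate follows.
\end{proof}

Let $B'\subset Y_n$ be the inverse image of $\mathrm{supp}(\rho)$. It is compact.

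\begin{prop}\label{prop:lift}
There are linear maps $R_\chi:\cH_\chi\to\cS_c(Y_n)$ such that, for all $f\in\cH_\chi$ and all $k$,
\[
\iota R_\chi f=f,\qquad\mathrm{supp}(R_\chi f)\subset B',\qquad\|R_\chi f\|_{C^k}\prec\|f\| .
\]
\end{prop}

\begin{proof}
Define an endomorphism of $\cH_\chi$ by $T_\chi f:=P_\chi\iota(\rho_\chi\pi^*f)$. By \eqref{eq:iota}, we have $(T_\chi f,\bar f)=\int\rho_\chi|\pi^*f|^2$. So Lemma \ref{lem:cut} shows that $T_\chi$ is invertible and that $\|T_\chi^{-1}\|\prec1$. Put
\[
\phi:=\rho_\chi\,\pi^*(T_\chi^{-1}\Pi_\chi f),\qquad R_\chi f:=\kappa_\chi\phi .
\]
By \eqref{eq:chain} and Theorem \ref{thm:proj},
\[
\iota R_\chi f=\Pi_\chi\iota\phi=\Pi_\chi P_\chi\iota\phi=\Pi_\chi^2f=f .
\]
The bounds follow from Lemma \ref{lem:cut} and Proposition \ref{prop:poly}(ii).
\end{proof}

\subsection{The image of the Schwartz space}

\begin{thm}[cf.\ Theorem \ref{B}]\label{thm:B}
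We have $\iota(\cS(\Bun))=\cH^\infty$. The series $Rf:=\sum_\chi R_\chi P_\chi f$ defines a continuous linear map from $\cH^\infty$ to the smooth sections on $Y_n$ supported in $B'$, and $\iota R=\mathrm{id}$.
\end{thm}

\begin{proof}
Let $f\in\cH^\infty$. By Propositions \ref{prop:lift} and \ref{prop:poly}(iii), the series converges in every $C^k$-norm, and $\|Rf\|_{C^k}$ is bounded by a seminorm of $f$. By Proposition \ref{prop:L2}, we may apply $\iota$ term by term. This gives $\iota Rf=\sum_\chi P_\chi f=f$.

Conversely, let $\phi$ be a Schwartz section on a standard chart. Let $A$ be a monomial in $D_1,\dots,D_n$, and let $\tilde A^t$ be the transpose of a lift of $A$. It is an algebraic differential operator, so it acts continuously on Schwartz sections. For $f_j\in\cH_\chi$ we have
\[
(\iota\tilde A^t\phi,f_j)=A(\chi)\,(\iota\phi,f_j).
\]
For compactly supported $\phi$ this follows from \eqref{eq:eig}, and the general case follows by Proposition \ref{prop:L2}(ii). Therefore
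\[
\sum_\chi|A(\chi)|^2\|P_\chi\iota\phi\|^2=\|\iota\tilde A^t\phi\|^2<\infty .
\]
As $A$ is arbitrary, $\iota\phi\in\cH^\infty$.
\end{proof}

\subsection{Essential self-adjointness}

\begin{thm}[cf.\ Theorem \ref{C}]\label{thm:C}
If $g\ge4$, then $S(\cA)=\cH^\infty$. On this domain the elements of $\cA$ have strongly commuting normal closures, and the symmetric ones are essentially self-adjoint.
\end{thm}

\begin{proof}
The inclusion $\cH^\infty\subset S(\cA)$ follows from \eqref{eq:eig} by termwise differentiation. Conversely, let $f\in S(\cA)$, and let $f^{(a)}\in\cH$ be the restriction of $D_af$ to $M$. We claim that, for each $x\in X$,
\begin{equation}\label{eq:comm}
D_aH_xf=H_xf^{(a)}\quad\text{on }M .
\end{equation}

Let $N_x\subset M$ be the set of bundles having a modification at $x$ outside $M$. It is Zariski closed, of codimension at least $g-2\ge2$. Outside $N_x$, the claim follows from \eqref{eq:oper}.

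On a compact set, the $\varepsilon$-neighborhood of $N_x$ has volume $O(\varepsilon^4)$. Choose cutoffs $\zeta_\varepsilon$ supported in this neighborhood and equal to $1$ near $N_x$, whose derivatives of order at most two are $O(\varepsilon^{-2})$. For $\psi\in C_c^\infty(M)$, the half-densities $\zeta_\varepsilon\psi$ and $D_a^t(\zeta_\varepsilon\psi)$ are bounded in $\cH$, and their supports shrink to a null set. So they tend weakly to zero. Testing \eqref{eq:comm} against $(1-\zeta_\varepsilon)\psi$ and letting $\varepsilon\to0$ proves the claim.

Combining \eqref{eq:comm} with \eqref{eq:oper} gives
\[
L_0\,\mathbb Hf+\sum_aq_a\,\mathbb Hf^{(a)}=0
\]
as an $\cH$-valued distribution on $X$. Pair this with $f_j\in\cH_\chi$ and use $L_0\beta_j=-\chi\beta_j$. We get
\[
\sum_aq_a\beta_j\,\bigl((f^{(a)},f_j)-\chi_a(f,f_j)\bigr)=0 .
\]
Hence $P_\chi f^{(a)}=\chi_aP_\chi f$. Since $f^{(a)}$ again lies in $S(\cA)$, we can iterate, and we conclude that $f\in\cH^\infty$.

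By \eqref{eq:eig}, each element of $\cA$ acts by a scalar on each $\cH_\chi$. Its closure from $\cH^\infty$ is thus the corresponding diagonal operator on its maximal domain. The remaining assertions follow.
\end{proof}

\subsection{Higher rank and a conjecture}

Theorem \ref{A} has an analogue for $\PGL_m$, under the Compactness Conjecture of \cite{EFK2}. It is shown there that this conjecture implies the following. The Hilbert space has an orthonormal basis of joint eigenvectors $f_j$. Each has an oper $L_j$ of order $m$, and each oper occurs finitely often. The eigenvalue $\beta_j$ of the first fundamental Hecke operator is a smooth section of $|K|^{1-m}$ with $L_j\beta_j=0$ and $L_j^t\overline{\beta_j}=0$.

\begin{prop}\label{prop:m}
Assume the Compactness Conjecture for $\PGL_m$ on $X$. Then every $f_j$ with $\beta_j\ne0$ comes from the Schwartz space of the stack of $\PGL_m$-bundles.
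\end{prop}

\begin{proof}
Formula \eqref{eq:chain} and Proposition \ref{prop:L2}(i) hold with the same proofs. Write $L:=L_j$ and $\beta:=\beta_j$. Let $q_1,\dots,q_N$ be a basis of the space of differences of opers. These are holomorphic operators of order less than $m$. On $X^N$, put
\[
\kappa:=\det\bigl((q_a^t\,\overline{q_b\beta})(x_a)\bigr)_{a,b}.
\]
For a test half-density $\psi$, the coefficient of $\iota(\kappa\psi)$ along $f_i$ is that of $\psi$ multiplied by
\[
d_i:=\det\Bigl(\int_Xq_a\beta_i\cdot\overline{q_b\beta}\Bigr)_{a,b}.
\]

If $L_i\ne L$, then $d_i=0$, because for every $b$
\[
\int_X(L-L_i)\beta_i\cdot\overline{q_b\beta}=\int_X\beta_i\cdot\overline{q_b}\,L^t\bar\beta=0 .
\]
On the other hand, $d_j$ is the Gram determinant of the sections $q_a\beta$. They are linearly independent. Indeed, if $q\beta=0$, then $q$ kills a nonzero monodromy-invariant space of local solutions of $L$. By irreducibility it kills all of them, so $q=0$. Thus $d_j>0$. (This is the positivity used by Dimakis and Wentworth \cite{DW}.)

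Choose $\psi$ whose projection to the finite-dimensional span of $\{f_i\mid L_i=L\}$ is $f_j/d_j$. Then $\iota(\kappa\psi)=f_j$.
\end{proof}

The proof of Theorem \ref{B} uses the inequality $|\kappa_\chi|\prec\kappa_0$, for which we have no substitute when $m\ge3$.

Theorem \ref{B} says nothing about the kernel of $\iota$. We expect that the eigenfunctions also account for the distributions supported on unstable bundles.

\begin{conj}
For $\PGL_2$, the span of the Hecke eigenfunctions is weakly dense in the space of distributions on $\Bun$. Equivalently, if $\phi\in\cS(\Bun)$ satisfies $\iota\phi=0$, then every distribution on $\Bun$ vanishes on $\phi$.
\end{conj}

\end{document}
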